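# Online Load Balancing on Unrelated Machines with Constant Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jobs arrive online and must be assigned to unrelated machines, and earlier jobs may be reassigned. We give a deterministic polynomial-time algorithm that keeps the makespan within a factor $2+\varepsilon$ of optimal using $O_\varepsilon(1)$ amortized reassignments per job. Previous algorithms had either a super-constant ratio or logarithmic recourse, even for restricted assignment. The guarantee extends to arbitrary reassignment costs and to every $\ell_q$ norm of the loads. With arbitrary costs, we also show that deterministic algorithms achieve constant recourse for makespan exactly when the ratio exceeds 2, and that polynomial dependence on $1/\varepsilon$ is necessary.

## 1. Introduction

There are $m$ machines, and jobs $1,\dots,n$ arrive one at a time. On arrival, job $j$ reveals a size $p_{ij}\in(0,\infty]$ for each machine $i$, at least one of them finite, and a reassignment cost $c_j>0$. *Restricted assignment* is the case $p_{ij}\in\{p_j,\infty\}$.

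After job $t$ arrives, the algorithm outputs an assignment $\sigma_t$ of jobs $1,\dots,t$. The load of machine $i$ is $L_i(\sigma)=\sum_{j:\sigma(j)=i}p_{ij}$. The objective is $\|L(\sigma)\|_q$, and $q=\infty$ gives the *makespan*. Let $\mathrm{OPT}_t$ be the optimum for the first $t$ jobs.

An algorithm is *$\rho$-competitive with amortized recourse $\beta$* if, for every $t$,
$$\|L(\sigma_t)\|_q\le\rho\,\mathrm{OPT}_t
\qquad\text{and}\qquad
\sum_{s\le t}\ \sum_{j<s:\ \sigma_s(j)\ne\sigma_{s-1}(j)}c_j\ \le\ \beta\sum_{j\le t}c_j .$$
With unit costs, $\beta$ is the average number of reassignments per job.

### Previous results

Without recourse, the optimal ratio for makespan is $\Theta(\log m)$ [1, 4]. The best known results with recourse are compared with ours below.

| Source | Setting | Ratio | Amortized recourse |
|---|---|---|---|
| Gupta, Kumar, Stein [11] | restricted, unit costs | $O(\log\log mn)$ | $O(1)$ |
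| Berndt, Eberle, Megow [6] | restricted, arbitrary costs | $O(\log\log mn)$ | $O(1)$ |
| Krishnaswamy, Li, Suriyanarayana [12] | unrelated, unit costs, randomized | $O\big(\frac{\log\log n}{\log\log\log n}\big)$ | $O(1)$ |
| Krishnaswamy, Li, Suriyanarayana [12] | unrelated, unit costs | $2+\varepsilon$ | $O(\varepsilon^{-5}\log\frac1\varepsilon\cdot\log n)$ |
| **This paper** | unrelated, arbitrary costs | $2+\varepsilon$ | $O(\varepsilon^{-2}\log\frac2\varepsilon)$ |

For fractional assignments, [12] achieves ratio $1+\varepsilon$ with constant recourse, and the dependence on $n$ enters when that solution is rounded. These works leave open whether an integral assignment can have both constant ratio and constant recourse.

For $\ell_q$ norms, the optimal deterministic ratio without recourse is $\Theta(q)$ when $m$ is large [2]. We know of no earlier result for these norms on unrelated machines in which both ratio and recourse are absolute constants.

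### New results

All hidden constants are absolute.

**Theorem 1.** For every $\varepsilon\in(0,1]$ and $q\in[1,\infty]$, there is a deterministic $(2+\varepsilon)$-competitive algorithm for unrelated machines with arbitrary reassignment costs whose amortized recourse is $O(\varepsilon^{-2}\log(2/\varepsilon))$. It needs no advance information about the jobs. For makespan it runs in polynomial time. For finite $q$ it uses polynomially many real arithmetic operations, including powers.

**Theorem 2.** If a bound $T\ge\mathrm{OPT}_n$ is given in advance, the objective can be kept at most $(2+\varepsilon)T$ with amortized recourse $O(1/\varepsilon)$.

**Theorem 3.** Let $b\ge1$ be an integer. Suppose a deterministic algorithm keeps the makespan below $2+1/(4b^2)$ on all restricted-assignment instances with optimum 1 and arbitrary reassignment costs. Then its amortized recourse is at least $b/5$ on some such instance with $O(b^5)$ jobs. This holds regardless of running time.

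By Theorem 3, ratio $2+\varepsilon$ requires recourse $\Omega(\varepsilon^{-1/2})$, and ratio 2 requires recourse $\Omega(n^{1/5})$. Together with Theorem 1 this gives a sharp threshold.

> With arbitrary reassignment costs, a deterministic $\rho$-competitive algorithm for makespan with constant amortized recourse exists if and only if $\rho>2$. The optimal recourse at ratio $2+\varepsilon$ is $(1/\varepsilon)^{\Theta(1)}$ as $\varepsilon\to0$.

The constant 2 cannot be lowered for unit costs either. On unit-size instances with optimum 1, a ratio below 2 forces the algorithm to maintain a matching, which requires $\Omega(\log n)$ amortized recourse [10].

### Approach

The starting point is the work of Buchbinder, Gupta, Hathcock, Karlin and Sarkar [9] on online matroid intersection, which builds on Bernstein, Holm and Rotenberg [7]. They view arrivals as buyers in a market, show that equilibrium prices only rise, and charge the recourse to that rise. Monotone dual variables also drive the flow analyses in [11, 12].

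In [9] the market is fractional and appears only in the analysis. Our algorithm runs a market on the indivisible jobs, so there is nothing to round. Two features make this work:

- A job pays a surcharge for being away from the machine it had before the current arrival. Every real reassignment therefore saves the job a definite amount at the new prices.
- Supply meets demand only up to one job per machine. This allows prices to be monotone despite indivisibility.

The market may move a job many times while handling one arrival, but only the net change is carried out. A telescoping sum bounds the net changes by the final prices, and comparison with the optimum bounds the final prices.

Approximate best responses come from Bertsekas's auction algorithm [8]. Relaxation by one item is familiar from offline scheduling [13] and from markets for fair division [5]. Charging separately for $p_{ij}^q$ follows Azar and Epstein [3].

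## 2. The market

### Definition

The market has a cap $H>0$ and a continuous nondecreasing *supply function* $y:[0,\infty)\to[0,\infty)$ with $y(u)>0$ for $u>0$. Each job $j$ comes with a nonempty set $N(j)$ of permitted machines, on which its size is finite. It also has *base charges* $a_{ij}\ge0$ for $i\in N(j)$.

Each machine has a price $h_i$, which starts at 0 and never decreases. Define
$$Y(x)=\int_0^x y(u)\,du,\qquad S(h)=\sum_iY(h_i),\qquad
\pi_{ij}(h)=a_{ij}+\int_0^{h_i}\min\{p_{ij},y(u)\}\,du .$$
We call $\pi_{ij}$ the *charge* of job $j$ on machine $i$. For makespan, $y$ will be constant and the charge will simply be $p_{ij}h_i$.

The market keeps a working assignment $\sigma$. Let $L_i$ be the load of machine $i$ under $\sigma$, and let $M_i$ be the largest size of a job on $i$, with $M_i=0$ if there is none. Machine $i$ is *overloaded* if
$$L_i-M_i>y(h_i).$$

While job $t$ is being processed, define for $j\le t$ and $i\in N(j)$
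$$\kappa_{ij}=\begin{cases}\pi_{ij}(h)+c_j&\text{if }j<t\text{ and }i\ne\sigma_{t-1}(j),\\ \pi_{ij}(h)&\text{otherwise.}\end{cases}$$
The surcharge $c_j$ refers to the previous *output* $\sigma_{t-1}$, so it does not change when $\sigma$ changes. The *regret* of job $j$ is
$$r_j=\kappa_{\sigma(j)j}-\min_{i\in N(j)}\kappa_{ij}.$$

**Processing job $t$.**

1. Start from $\sigma=\sigma_{t-1}$. Put $t$ on a machine $i\in N(t)$ minimizing $\kappa_{it}$.
2. While there is an overloaded machine, pick one, say $i$. Raise $h_i$ continuously, possibly by zero, until one of the following holds. Apply the first case that holds.
   - (a) $S(h)=H$. Halt with failure.
   - (b) Machine $i$ is no longer overloaded. End the iteration.
   - (c) Some job $j$ on $i$ has $r_j=c_j/2$. Move $j$ to a machine $i'\in N(j)$ minimizing $\kappa_{i'j}$.
3. Output $\sigma_t=\sigma$. Denote the current price vector by $h^t$.

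Each raise ends, because $Y$ is unbounded. Moves in step 2 are internal computation. Only differences between consecutive outputs count as recourse.

### Analysis

**Lemma 4 (invariants).** At every moment:

- (I1) $0\le r_j\le c_j/2$ for every job $j$ placed so far;
- (I2) if $h_i>0$, then $L_i\ge y(h_i)$.

On $n$ jobs, step 2 performs $O(n+nH/c_{\min})$ iterations in total, where $c_{\min}=\min_jc_j$.

*Proof.* We list the events that affect regrets.

- When a new arrival begins, the surcharges are reset. Each old job now has surcharge 0 on its current machine and $c_j$ on all others, so no regret increases. The new job is placed with regret 0.
- A move lowers the regret of the moved job from $c_j/2$ to 0. It changes no other regret.
- Raising $h_i$ from $x$ to $x'$ can increase only the regrets of jobs on $i$. Each changes continuously and grows by at most $Y(x')-Y(x)$. The raise stops before any of them exceeds $c_j/2$.

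This proves (I1).

For (I2), note that $y(h_i)\le L_i-M_i$ throughout a raise of $h_i$. A job leaves $i$ only when $i$ is overloaded, and the remaining load is then at least $L_i-M_i>y(h_i)$. Adding a job preserves (I2).

The sum of the regrets is nonnegative, and all its increases total at most $nH$. Hence there are at most $2nH/c_{\min}$ moves. A machine becomes overloaded only by receiving a job, so case (b) occurs at most once per arrival or move. ∎

Let $C$ be the total cost of the jobs received so far. Let $\sigma^*$ be any assignment of them with $\sigma^*(j)\in N(j)$. By (I1),
$$\pi_{\sigma(j)j}\le\kappa_{\sigma(j)j}\le\kappa_{\sigma^*(j)j}+\tfrac12c_j\le\pi_{\sigma^*(j)j}+\tfrac32c_j .$$
Summing over $j$ shows that at every moment
$$\sum_j\pi_{\sigma(j)j}(h)\le\sum_j\pi_{\sigma^*(j)j}(h)+\tfrac32C. \tag{1}$$

The next lemma is the main step. It assumes nothing about the optimum.

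**Lemma 5 (prices pay for recourse).** Suppose jobs $1,\dots,n$, of total cost $C$, are processed without failure. Then the total recourse is at most $C+4S(h^n)$.

*Proof.* Let $R_t$ be the recourse at time $t$. Put
$$\Phi_t=\sum_{j\le t}\pi_{\sigma_t(j)j}(h^t),$$
with $\Phi_0=0$ and $h^0=0$. We pass from $\Phi_{t-1}$ to $\Phi_t$ in three steps.

*Change the prices, keeping the assignment $\sigma_{t-1}$.* No machine is overloaded under $(\sigma_{t-1},h^{t-1})$. Hence, for every $u\ge h_i^{t-1}$,
$$\sum_{j:\sigma_{t-1}(j)=i}\min\{p_{ij},y(u)\}\le2y(u).$$
Indeed, the largest job contributes at most $y(u)$, and the others have total size at most $y(h_i^{t-1})\le y(u)$. Integrating from $h_i^{t-1}$ to $h_i^t$ and summing over $i$ gives
$$\sum_{j<t}\pi_{\sigma_{t-1}(j)j}(h^t)\le\Phi_{t-1}+2\big(S(h^t)-S(h^{t-1})\big). \tag{2}$$

*Move the old jobs.* Suppose $j<t$ and $\sigma_t(j)\ne\sigma_{t-1}(j)$. Then (I1), at the moment $\sigma_t$ is output, gives
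$$\pi_{\sigma_t(j)j}(h^t)+c_j\le\pi_{\sigma_{t-1}(j)j}(h^t)+\tfrac12c_j .$$
The other old jobs have the same charge under both assignments. Therefore
$$\sum_{j<t}\pi_{\sigma_t(j)j}(h^t)+\tfrac12R_t\le\sum_{j<t}\pi_{\sigma_{t-1}(j)j}(h^t). \tag{3}$$

*Add the new job.* Job $t$ has no surcharges at time $t$. Compare its machine with its *final* machine $\sigma_n(t)$. By (I1) and the monotonicity of prices,
$$\pi_{\sigma_t(t)t}(h^t)\le\pi_{\sigma_n(t)t}(h^t)+\tfrac12c_t\le\pi_{\sigma_n(t)t}(h^n)+\tfrac12c_t. \tag{4}$$

Combining (2), (3) and (4),
$$\Phi_t-\Phi_{t-1}+\tfrac12R_t\le2\big(S(h^t)-S(h^{t-1})\big)+\pi_{\sigma_n(t)t}(h^n)+\tfrac12c_t .$$
Summing over $t$ yields
$$\Phi_n+\tfrac12\sum_tR_t\le2S(h^n)+\Phi_n+\tfrac12C .$$
Cancelling $\Phi_n$ finishes the proof. ∎

## 3. A fixed guess of the optimum

Fix $\delta\in(0,1]$ and a guess $T$, and scale the sizes so that $T=1$. Set $N(j)=\{i:p_{ij}\le1\}$.

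In Sections 3.1 and 3.2 we assume that the jobs received so far have an assignment $\sigma^*$ whose load vector satisfies $\|L^*\|_q\le1$. Then $\sigma^*(j)\in N(j)$ for all $j$, so (1) applies.

### 3.1 Makespan

Take $y\equiv1+\delta$ and $a_{ij}=0$. Then $\pi_{ij}=p_{ij}h_i$ and $S(h)=(1+\delta)\sum_ih_i$.

**Lemma 6.** Every output has makespan at most $2+\delta$. At every moment, $S(h)\le3C/\delta$.

*Proof.* An output has no overloaded machine, so $L_i\le1+\delta+M_i\le2+\delta$. By (I2) and (1),
$$(1+\delta)\sum_ih_i\le\sum_ih_iL_i\le\sum_ih_iL_i^*+\tfrac32C\le\sum_ih_i+\tfrac32C .$$
Thus $\sum_ih_i\le3C/(2\delta)$, and so $S(h)\le3C/\delta$. ∎

When $\mathrm{OPT}_n\le T$ is promised, the cap can therefore be dropped. Lemmas 5 and 6 then give makespan at most $(2+\delta)T$ with amortized recourse at most $1+12/\delta$.

### 3.2 The $\ell_q$ norm for $1<q<\infty$

Suppose an upper bound $D$ on the total cost is known. Put
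$$\theta=(1+\delta)^q,\qquad\lambda=\frac{3D}{2(\theta-1)},\qquad f(x)=\lambda x^q .$$
Take $y=(f')^{-1}$ and $a_{ij}=f(p_{ij})$.

**Lemma 7.** Every output has $\|L\|_q\le2(1+\delta)$. At every moment, $S(h)\le6D/\delta$.

*Proof.* We have $\pi_{ij}=g_i(p_{ij})$, where
$$g_i(p)=f(p)+\int_0^{h_i}\min\{p,y(u)\}\,du=\int_0^p\max\{h_i,f'(x)\}\,dx .$$
The second equality follows by computing the area of $\{(x,u):0\le x\le p,\ f'(x)\le u\le h_i\}$ in two ways. Write $y_i=y(h_i)$. The two formulas show that:

- $g_i$ is convex with $g_i(0)=0$, and hence superadditive;
- $g_i(p)=ph_i$ for $p\le y_i$;
- $g_i(p)\le f(p)+Y(h_i)$, with equality for $p\ge y_i$.

Taking $p=y_i$ gives $y_ih_i=f(y_i)+Y(h_i)$. Since $y_ih_i=y_if'(y_i)=qf(y_i)$, we also have $Y(h_i)=(q-1)f(y_i)$.

Let $z_i=\max\{y_i,M_i\}$. We claim that
$$\sum_{j:\sigma(j)=i}\pi_{ij}\ge f(z_i)+Y(h_i). \tag{5}$$
If $M_i\ge y_i$, the left side is at least $g_i(M_i)=f(M_i)+Y(h_i)$. Otherwise $h_i>0$, and every job on $i$ has charge $p_{ij}h_i$. By (I2), the left side is then $L_ih_i\ge y_ih_i=f(y_i)+Y(h_i)$. This proves (5).

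For any $\alpha\ge1$, superadditivity and convexity give
$$\sum_{j:\sigma^*(j)=i}\pi_{ij}\le g_i(L_i^*)\le\frac{g_i(\alpha L_i^*)}{\alpha}\le\alpha^{q-1}f(L_i^*)+\frac{Y(h_i)}{\alpha}.$$
Substituting this and (5) into (1), we obtain
$$\lambda\|z\|_q^q+\Big(1-\frac1\alpha\Big)S(h)\le\lambda\alpha^{q-1}+\tfrac32D. \tag{6}$$

With $\alpha=1$, the right side of (6) equals $\lambda\theta$. Hence $\|z\|_q\le1+\delta$ at every moment. In an output, $L_i\le y_i+M_i\le2z_i$, which proves the first assertion.

For the second, $\theta-1\ge q\delta$ gives $\lambda\theta\le\frac32D\big(1+\frac1{q\delta}\big)$. If $q\delta\le1$, then
$$S(h)=(q-1)\sum_if(y_i)\le q\lambda\theta\le\tfrac32D\big(q+\tfrac1\delta\big)\le3D/\delta .$$
If $q\delta>1$, then $\lambda\theta\le3D$. Take $\alpha=1+\delta$ in (6) and multiply by $1+\delta$ to get
$$\delta S(h)\le\lambda\theta+\tfrac32(1+\delta)D\le6D .\qquad∎$$

### 3.3 A procedure that detects a wrong guess

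**Proposition 8.** Let $q\in(1,\infty]$, $\delta\in(0,1]$ and $T,B>0$. There is a deterministic online procedure $\mathrm{Run}(T,B)$, for job sequences of total cost at most $B$, with these properties.

1. After each job, it either outputs an assignment with objective at most $2(1+\delta)T$ or halts with failure.
2. It fails only if the jobs it has received have optimum greater than $T$.
3. The total recourse of its outputs is at most $58B/\delta$.
4. On $n$ jobs it performs $O(n^3/\delta)$ iterations.

*Proof.* Increase the cost of the $k$-th job received by $B/(2k^2)$. The total cost is then at most $D:=2B$, and $c_{\min}\ge B/(2n^2)$.

Run the market of Section 3.1 or 3.2 with these costs and with cap $H=7D/\delta$. Also declare failure if some $N(j)$ is empty, or if the assignment about to be output has objective greater than $2(1+\delta)T$.

Property 1 holds by construction. If the optimum is at most $T$, then every $N(j)$ is nonempty, and Lemmas 6 and 7 exclude the other two kinds of failure. This gives property 2. Lemma 5, applied to the successfully processed prefix, bounds the recourse by $D+4H\le58B/\delta$. Property 4 follows from Lemma 4. ∎

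**Implementation.** An iteration computes the price at which each of the events (a), (b), (c) would occur and takes the smallest. For makespan, the equations are linear. Each new price in case (c) has the form $\mu h_{i'}+\nu$, where $h_{i'}$ is an existing price and $\mu,\nu$ are rationals of polynomial size determined by the input. Bit lengths thus grow additively, and the running time is polynomial. For finite $q$, the equations are solved in closed form using powers.

## 4. Proofs of Theorems 1 and 2

For $q=1$, placing each job where it is smallest is optimal and needs no recourse. Assume $q>1$.

To *start a run* with guess $T$ on a set $A$ of jobs, we set $B=2c(A)$, where $c(A)=\sum_{j\in A}c_j$. We create a fresh copy of $\mathrm{Run}(T,B)$ and feed it the jobs of $A$. If it does not fail, we adopt its last assignment and discard the intermediate ones.

Adopting this assignment costs at most $B/2$. The total recourse due to the run, including its later outputs, is therefore at most $59B/\delta$.

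**Proof of Theorem 2.** Let $\delta=\varepsilon/2$, and start a run on the first job. Feed each new job to the current run, unless the total cost would exceed its $B$. In that case, start a new run on all jobs so far.

No run fails. The values of $B$ more than double from one run to the next, so at any time their sum is at most four times the total cost. The amortized recourse is $O(1/\delta)$. ∎

**Proof of Theorem 1.** We use the standard device of guessing the optimum geometrically and freezing old jobs. Let $\delta=\varepsilon/22$ and $T_k=(1+\delta)^k\,\mathrm{OPT}_1$. Let $W$ be the least integer with $(1+\delta)^W\ge\delta^{-2}$, so that $W=O(\delta^{-1}\log(1/\delta))$.

The algorithm keeps a phase number $k$, initially 0. Let $J_s$ be the set of jobs whose first assignment is output in phase $s$. Let $\tau_s$ be the restriction to $J_s$ of the last assignment output in phase $s$. Both are empty if that phase has no output.

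In phase $k$, the jobs in $J_s$ with $s\le k-W$ are *frozen* and are placed according to $\tau_s$. All other jobs, including the arriving one, are *active*. They are placed by a run with guess $T_k$. When a job arrives:

1. Feed it to the current run. If there is no current run, or the active cost would exceed its $B$, instead start a new run on the active jobs.
2. While the run fails, increase $k$ by one and start a run with guess $T_k$ on the jobs that are now active.

Step 2 ends at the latest when $T_k\ge\mathrm{OPT}_t$.

*Competitive ratio.* If $k\ge1$ at time $t$, then some subset of the first $t$ jobs has optimum greater than $T_{k-1}$. Hence $T_k\le(1+\delta)\mathrm{OPT}_t$. This also holds for $k=0$.

The active jobs have objective at most $2(1+\delta)T_k$. The jobs of $J_s$ were active in phase $s$, so $\|L(\tau_s)\|_q\le2(1+\delta)T_s$. By the triangle inequality, the frozen jobs add at most
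$$\sum_{s\le k-W}2(1+\delta)T_s\le2(1+\delta)\cdot\delta^2T_k\cdot\frac{1+\delta}{\delta}\le8\delta T_k .$$
The objective is thus at most $(2+10\delta)(1+\delta)\mathrm{OPT}_t\le(2+\varepsilon)\mathrm{OPT}_t$.

*Recourse.* Consider the execution up to any time $t$, and let $C$ be the total cost so far. Each job is frozen at most once, so freezing costs at most $C$.

Call a run *used* if it supplies at least one output of the overall algorithm. Other runs cause no recourse. A used run in phase $k$ was started on a subset of $A_k=J_{k-W+1}\cup\dots\cup J_k$, so it has $B\le2c(A_k)$. Within a phase, the values of $B$ more than double from run to run. Their sum over the used runs of phase $k$ is therefore at most $4c(A_k)$.

Each job lies in at most $W$ of the sets $A_k$. The total recourse is at most
$$C+\frac{59}{\delta}\cdot4WC=O\big(\varepsilon^{-2}\log(2/\varepsilon)\big)\,C .$$

*Running time.* Each arrival and each change of phase starts at most one run. There are $O(1+\delta^{-1}\log(\mathrm{OPT}_n/\mathrm{OPT}_1))$ phases. This is polynomial in the input length and $1/\varepsilon$. ∎

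## 5. Proof of Theorem 3

Set
$$\Lambda=4b^2,\qquad\gamma=1/\Lambda,\qquad d=64b^3,\qquad K=4d,\qquad P=Kb^2/2 .$$
Use $(b+1)K$ machines and three kinds of jobs.

| Kind | Size | Reassignment cost |
|---|---|---|
| heavy | $1$ | $b$ |
| filler | $1$ | $1$ |
| probe | $\gamma$ | $1/b$ |

Heavy jobs and fillers are called *unit jobs*.

**The adversary.** First release $K$ heavy jobs, each allowed on every machine. Set $U=\varnothing$, and play $b$ rounds of the following form.

1. Add to $U$ every machine that currently holds a heavy job.
2. Release fillers, allowed exactly on the current $U$, until the total number of fillers is $|U|-d$.
3. While at least $d$ machines of $U$ hold two unit jobs, release a probe allowed exactly on those machines.

Stop as soon as $P$ probes in total have been released and assigned. Also stop if the algorithm ever outputs makespan at least $2+\gamma$. Until then no machine holds three unit jobs, so $|U|\ge K/2>d$ in step 2. Each round adds at most $K$ machines to $U$, so $|U|\le bK$ throughout.

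**The instance has optimum 1.** We construct an assignment of makespan 1, however the game ended. Here $U$ denotes the final set.

*Probes.* While some empty machine is allowed for at least $\Lambda$ unassigned probes, put $\Lambda$ of them on it. This fills at most $P/\Lambda=d/2$ machines.

Each remaining probe has at least $d/2$ allowed machines that are still empty. Each empty machine is allowed for fewer than $\Lambda$ remaining probes. By double counting, the number of remaining probes is at most
$$\frac{|U|\Lambda}{d/2}\le32b^3=d/2 .$$
Put each of them on any allowed machine that was not filled. No machine receives more than $\Lambda$ probes. The set $Z$ of machines holding probes satisfies $|Z|\le d$.

*Fillers.* Take the fillers in order of arrival. A filler with allowed set $U'$ is among the first $|U'|-d\le|U'\setminus Z|$ fillers. So it can be put on an empty machine of $U'\setminus Z$.

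*Heavy jobs.* Put them on $K$ distinct machines outside $U$.

Every nonempty prefix of the instance therefore has optimum 1. By hypothesis, the algorithm never outputs makespan $2+\gamma$ or more.

**The recourse is at least $Kb^2/2$.** There are two cases.

Suppose $P$ probes are released. The machine that receives a new probe held two unit jobs just before, and it can hold at most one afterwards. So each probe forces a unit job to move, at cost at least 1. The recourse is at least $P=Kb^2/2$.

Otherwise, all $b$ rounds are completed. At the end of a round, $U$ holds fewer than $|U|+d$ unit jobs, of which exactly $|U|-d$ are fillers. So it holds fewer than $2d=K/2$ heavy jobs. After step 1 of that round it held all $K$ of them. Each round therefore costs at least $bK/2$, and the total is again at least $Kb^2/2$.

The released jobs have total cost at most $Kb+bK+P/b=\frac52Kb$. The amortized recourse is therefore at least $b/5$. The number of jobs is at most $K+bK+P=O(b^5)$. ∎

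## 6. Remaining questions

We have not determined the exact exponent of $1/\varepsilon$. For makespan with arbitrary costs and a known optimum, it lies between $1/2$ and $1$. Theorem 3 uses unequal costs and an adaptive adversary. It leaves open whether ratio exactly 2 admits constant recourse for unit costs, or for randomized algorithms against an oblivious adversary.
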